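# OPTIMAL ESTIMATION OF DENSITIES, DISTRIBUTIONS, MOMENTS AND QUANTILES BY RICHARDSON–LUCY DECONVOLUTION

Claude

*Autonomous unpublished manuscript*

To simulate from a distribution that is observed with error, one needs an estimator which is itself a distribution. A standard choice in applications is the Richardson–Lucy, or EM, algorithm, started from a flat density and stopped early. The method is more than fifty years old, but its statistical accuracy has not been determined. We show that, for positive densities on a bounded domain, the unmodified algorithm attains minimax-optimal convergence rates. For ordinary-smooth errors this holds for the density, the distribution function, quantiles and fractional moments, and in periodic problems it holds however smooth the density may be. Functionals that admit regular root-$n$ estimators are estimated efficiently, and the bootstrap is consistent for distribution functions and quantiles. For normal errors the algorithm is rate-optimal throughout a very wide range of stopping times.

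**1. Introduction.** Suppose a variable $W$ can be observed only after an independent error, of known distribution, has been added to it. Hall and Lahiri (2008) noted that resampling from the law of $W$ then requires an explicit estimator of that law. They found the best rates at which its distribution function, moments and quantiles can be estimated. Their estimator, like most for which optimality is known, comes from Fourier inversion. It is linear in the data, and it is not a probability distribution until it has been repaired.

Much applied deconvolution is done differently. One starts with a flat density, treats it as a prior, replaces it by the average of the resulting posterior densities, and repeats. This is the algorithm of Richardson (1972) and Lucy (1974). It is also the EM algorithm of emission tomography [Shepp and Vardi (1982)], the "smoothing by roughening" of Laird and Louis (1991), and the iterative unfolding of particle physics [D'Agostini (1995)]. Every iterate is a probability density. There is no kernel and no penalty, and smoothing is achieved only by stopping.

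We shall show that nothing is lost, in terms of convergence rates, by proceeding in this way. If the characteristic function of the error decays like $|t|^{-\alpha}$, then $k$ iterations act like a bandwidth $k^{-1/(2\alpha)}$. Suitable choices of $k$ give the optimal rate for the density, and the Hall–Lahiri rates for distribution functions, quantiles and absolute moments. In periodic problems there is no saturation: the algorithm exploits arbitrarily high smoothness while remaining positive. We also prove that, with exact data, the iterates converge in Kullback–Leibler divergence to every target density of finite entropy.

The main difficulty is that the algorithm is nonlinear and starts far from the target. Nothing obvious keeps the iterates bounded, or bounded away from zero. We show that their logarithms follow a gradient descent in a Sobolev space, up to errors that are controlled by the decrease in entropy. This forces the iterates into a small neighborhood of the target. A second argument shows that, once there, they behave like a linear method until well after the optimal stopping time.

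The results have limits. The variable $W$ takes values in a known cube or torus, and for optimal rates its density must be bounded away from zero. Ordinary-smooth errors must have $\alpha$ greater than the dimension, which makes their density bounded. On the cube, with ordinary-smooth errors, we prove optimality only for smoothness less than $\alpha$.

Optimal rates for density deconvolution are due to Carroll and Hall (1988) and Fan (1991). The theory for distribution functions and quantiles was developed further by Dattner, Goldenshluger and Juditsky (2011), Dattner, Reiß and Trabs (2016) and, in several dimensions, Scricciolo (2026). The nonparametric maximum likelihood estimator, which the algorithm seeks if it is never stopped, has been treated recently by Xiong, Ju and Rao (2026) and Hundrieser and Manole (2026). That estimator is discrete, and does not estimate the density of $W$.

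The monotonicity properties of the algorithm go back to Csiszár and Tusnády (1984) and Mülthei and Schorr (1989). Resmerita, Engl and Iusem (2007) studied weak convergence and stopping under deterministic noise. Aubin-Frankowski, Korba and Léger (2022) obtained the rate $k^{-1}$ for the fit to the distribution of the observations. Silverman et al. (1990) and Eggermont and LaRiccia (1997) altered the algorithm by inserting smoothing steps. We know of no earlier proof that the original algorithm attains a minimax rate for the distribution of $W$.

Closest in technique is work on other iterations. Bissantz et al. (2007) proved optimality of linear Landweber iteration, and Neubauer (2000) gave a local theory for nonlinear Landweber iteration in Hilbert scales. Burger, Resmerita and Benning (2020) and Jin (2022) obtained rates for entropic and dual gradient methods with quadratic loss. Our first argument adapts the dual gradient idea to the EM update.

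## 2. Methodology.

2.1. *The estimator $\hat f_k$.* We observe independent copies $X_1,\dots,X_n$ of $X=W+\delta$, where $W$ and $\delta$ are independent. The density $f_\delta$ is known, and $W$ has an unknown density $f_W$ on a set $\mathcal W$. Either $\mathcal W$ is the *cube* $[0,1]^d$ and $\delta$ takes values in $\mathbb R^d$, or $\mathcal W$ is the *torus* $\mathbb R^d/\mathbb Z^d$ and addition is modulo 1. Put
$$Kh(x)=\int_{\mathcal W}f_\delta(x-w)h(w)\,dw,\qquad K^*\omega(w)=\int f_\delta(x-w)\omega(x)\,dx,$$
so that $f_X=Kf_W$. The algorithm is
$$\hat f_0=1,\qquad \hat f_{k+1}(w)=\hat f_k(w)\,\frac1n\sum_{j=1}^n\frac{f_\delta(X_j-w)}{K\hat f_k(X_j)}.\tag{2.1}$$
Its version for exact data is $\bar f_0=1$, $\bar f_{k+1}=\bar f_k\,K^*(f_X/K\bar f_k)$.

2.2. *Distribution, moment and quantile estimators.* We estimate $\int\varphi f_W$ by $\int\varphi\hat f_k$. When $d=1$ this gives the estimator $\widehat F_k(x)=\int_0^x\hat f_k$ of $F_W(x)$. It also gives the estimator $\hat\nu_q=\int|w-x|^q\hat f_k(w)\,dw$ of the absolute moment $\nu_q=E|W-x|^q$ about a given $x\in(0,1)$. Since $\widehat F_k$ is continuous and strictly increasing, we estimate $\xi_u=F_W^{-1}(u)$ by $\hat\xi_u=\widehat F_k^{-1}(u)$.

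2.3. *Empirical choice of $k$.* Let $\alpha$ be the exponent of decay of the characteristic function $f_\delta^{\rm Ft}$, and choose $0<\gamma<\alpha/(\alpha+d)$ and $C_*>0$. Following Lepskii (1990), let $\hat k$ be the least $k\ge1$ such that
$$\|\hat f_k-\hat f_l\|_{L^2}\le 4C_*n^{-1/2}l^{(2\alpha+d)/(4\alpha)}\qquad\text{for all }k\le l\le n^\gamma.\tag{2.2}$$

## 3. Theory related to optimality.

3.1. *Function classes.* For $\alpha>d$, let $\mathcal F(\alpha)$ be the class of strictly positive, continuous error densities for which $(1+|t|)^\alpha|f_\delta^{\rm Ft}(t)|$ is bounded away from zero and infinity. Here $t\in2\pi\mathbb Z^d$ for the torus and $t\in\mathbb R^d$ for the cube. For the cube we also ask that, outside a bounded set, $f_\delta$ be smooth and each of its derivatives be bounded by a multiple of $f_\delta$. When $d=1$ the class contains the symmetrized Gamma density with $f_\delta^{\rm Ft}(t)=(1+t^2)^{-\alpha/2}$, which for $\alpha=2$ is the Laplace density.

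Write $H^s$ for the $L^2$-Sobolev space on $\mathcal W$, and $\mathcal B^s$ for the slightly larger Besov space $B^s_{2,\infty}$. Let $\mathcal G(s,L)$ be the class of densities satisfying $f_W\ge L^{-1}$ and $\|f_W\|_{\mathcal B^s}\le L$. Our main assumption is
$$f_\delta\in\mathcal F(\alpha),\quad f_W\in\mathcal G(s,L),\quad s>d/2,\quad\text{and }s<\alpha\text{ if }\mathcal W\text{ is the cube}.\tag{3.1}$$
An event holds *with high probability* if its probability tends to 1 uniformly over $\mathcal G(s,L)$. For nonnegative functions, put $D(f,h)=\int\{f\log(f/h)-f+h\}$. This is the Kullback–Leibler divergence when both are densities.

3.2. *Upper bounds for $\hat f_k$.* We begin with exact data. The target here need not be smooth, bounded or positive.

THEOREM 3.1. *Let $f_\delta\in\mathcal F(\alpha)$, and let $f_W$ be any density with $D(f_W,1)\le L$. Then, for all $k\ge1$,*
$$D(f_W,\bar f_k)\le C\inf_{z\in H^\alpha}\bigl\{D(f_W,e^z)+k^{-1}(1+\|z\|^2_{H^\alpha})\bigr\},\tag{3.2}$$
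*where $C$ depends only on $f_\delta$ and $L$. In particular, $D(f_W,\bar f_k)\to0$.*

The next result is our main theorem. Its two terms are those one would expect of a kernel estimator of high order with bandwidth $k^{-1/(2\alpha)}$.

THEOREM 3.2. *Assume (3.1), and let $0<\gamma<\alpha/(\alpha+d)$. With high probability, simultaneously for all $1\le k\le n^\gamma$,*
$$\|\hat f_k-f_W\|_{L^2}\le C\bigl\{k^{-s/(2\alpha)}+n^{-1/2}k^{(2\alpha+d)/(4\alpha)}\bigr\},\tag{3.3}$$
*where $C$ depends only on $f_\delta$, $s$, $L$ and $\gamma$.*

COROLLARY 3.3. *Assume (3.1). If $k\asymp n^{2\alpha/(2s+2\alpha+d)}$, then with high probability*
$$\|\hat f_k-f_W\|_{L^2}\le C_1n^{-s/(2s+2\alpha+d)}.\tag{3.4}$$
*The same holds for $k=\hat k$, with $C_1=7C_*$, provided $\gamma>2\alpha/(2s+2\alpha+d)$ and $C_*$ is at least the constant in (3.3).*

If no bound on that constant is available, one may take $C_*=\log\log n$ and lose only that factor.

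The periodic case also applies to densities in $B^s_{2,\infty}(\mathbb R^d)$ that are supported in $[0,1]^d$ and may vanish. Reduce the data modulo 1, and replace each observation, with probability $\frac12$, by a uniform variable. The target becomes $(f_W+1)/2$. If the wrapped error density is in $\mathcal F(\alpha)$, then $2\hat f_k-1$ attains (3.4) for every $s>d/2$, although it need not be positive.

For normal errors the choice of $k$ hardly matters. Put $m_n=\log n/\log\log n$.

THEOREM 3.4. *Let $\mathcal W$ be the cube, let $\delta$ be centered normal with covariance a positive multiple of the identity, and let $f_W\in\mathcal G(s,L)$ with $s>d/2$. Suppose $n^a\le k\le n^b$, where $0<a<b<\frac12$. Then with high probability*
$$D(f_W,\hat f_k)^{1/2}\le Cm_n^{-s}\quad\text{and, if }d=1,\quad\sup_x|\widehat F_k(x)-F_W(x)|\le Cm_n^{-s-1/2}.\tag{3.5}$$

3.3. *Rates for distribution, moment and quantile estimators.* For ordinary-smooth errors, functionals call for more iterations than the density does. A single value of $k$ serves for all of them.

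THEOREM 3.5. *Assume (3.1) with $s>3d/2$, and let $k\asymp n^{\alpha/(s+\alpha)}$.*

(a) *If $\varphi\in\mathcal B^a$ with $0<a<\alpha$, then $\int\varphi(\hat f_k-f_W)=O_p(n^{-(s+a)/(2s+2\alpha)})$, uniformly over $\mathcal G(s,L)$. If $d=1$ and $x,u\in(0,1)$, then, with the same uniformity,*
$$|\widehat F_k(x)-F_W(x)|+|\hat\xi_u-\xi_u|=O_p\bigl(n^{-(s+1/2)/(2s+2\alpha)}\bigr),\tag{3.6}$$
*and, on the interval $[0,1]$ and for $0<q<\alpha-\frac12$,*
$$\hat\nu_q-\nu_q=O_p\bigl(n^{-(s+q+1/2)/(2s+2\alpha)}\bigr).\tag{3.7}$$

(b) *Let $\varphi\in H^\alpha$, and let $\omega$ be the solution of $K^*\omega=\varphi$ with least norm in $L^2(f_X)$. Then, for each $f_W$,*
$$\int\varphi\hat f_k=\frac1n\sum_{j=1}^n\omega(X_j)+o_p(n^{-1/2}).$$

The range of $K^*$ on $L^2(f_X)$ is $H^\alpha$; see Appendix A.1. Part (b) therefore covers exactly those $\varphi\in L^2$ for which $\int\varphi f_W$ has a finite information bound, and $\omega-E\omega(X)$ is the efficient influence function [van der Vaart (1998), Section 25.5]. In particular, $\hat\nu_q$ is efficient when $q>\alpha-\frac12$.

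A density whose characteristic function is $O(|t|^{-\beta})$ has Besov smoothness $s=\beta-\frac12$. With this substitution, the squares of the rates in (3.6) and (3.7) are the rates $\rho_1$ and $\rho_4$ of Hall and Lahiri (2008).

3.4. *Lower bounds.* Standard arguments show that these rates cannot be improved over the classes used here.

THEOREM 3.6. *Let $L$ be sufficiently large. Consider any one of the estimation problems in (3.4)–(3.7), under the corresponding assumptions, with $q$ not an even integer in (3.7). Write $r_n$ for the stated rate. There is $c>0$ such that, for all large $n$ and every estimator, the error exceeds $cr_n$ with probability at least $c$ for some $f_W\in\mathcal G(s,L)$.*

3.5. *Limiting distributions.* A slight increase in $k$ makes the bias negligible. Let $\widehat F_k^*$ and $\hat\xi_u^*$ be obtained by running (2.1) on a resample of size $n$, drawn with replacement from the $X_j$'s.

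THEOREM 3.7. *Assume (3.1) with $d=1$ and $s>\frac32$. Let $kn^{-\alpha/(s+\alpha)}$ diverge, but no faster than $\log n$. Fix $f_W$ and $x=\xi_u\in(0,1)$. There are constants $V_n\asymp n^{-1}k^{(2\alpha-1)/(2\alpha)}$ such that*
$$V_n^{-1/2}\{\widehat F_k(x)-F_W(x)\}\qquad\text{and}\qquad V_n^{-1/2}f_W(x)(\hat\xi_u-\xi_u)$$
*are each asymptotically standard normal. The same is true conditionally on the data, in probability, if the differences are replaced by $\widehat F_k^*(x)-\widehat F_k(x)$ and $\hat\xi_u^*-\hat\xi_u$.*

## APPENDIX

Write $f=f_W$, $g=f_\delta$ and $p=f_X$. Let $P$ and $P_n$ denote expectation under $p$ and under the empirical distribution, and let $\|\cdot\|_X$ be the norm of $L^2(p)$. Constants implied by $\lesssim$ and $\asymp$ do not depend on $n$, $k$, the frequency $M\ge1$, or the choice of $f$ within its class.

**A.1. Spaces and operators.** We use the following standard facts on the torus and the cube; see Runst and Sickel (1996).

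- The spaces $H^\tau$ form an interpolation scale. If $\tau<s<\bar s$, then $\|u\|_{\mathcal B^s}\asymp\sup_MM^{s-\tau}\inf_z(\|u-z\|_{H^\tau}+M^{\tau-\bar s}\|z\|_{H^{\bar s}})$.
- If $s>d/2$, then $H^s$ and $\mathcal B^s$ are algebras of continuous functions, and composition with a smooth function maps bounded sets to bounded sets. Moreover, $\|uv\|_{H^s}\lesssim\|u\|_\infty\|v\|_{H^s}+\|v\|_\infty\|u\|_{H^s}$ (Moser's inequality).
- If $\|u\|_{\mathcal B^s}\le1$ with $d/2<s<\alpha$, then smoothing at frequency $M$ gives $z$ such that, for $0\le\tau<s$,
$$\|u-z\|_{H^\tau}\lesssim M^{\tau-s},\qquad\|u-z\|_\infty\lesssim M^{d/2-s},\qquad\|z\|_{H^\alpha}\lesssim M^{\alpha-s}.\tag{A.1}$$

Let $g\in\mathcal F(\alpha)$ and put $\kappa_x(w)=g(x-w)/p(x)$. For every density $f$ we have three properties.

(K1) $Kh\asymp p$, uniformly over all densities $h$ on $\mathcal W$.

(K2) $K^*$ maps $L^2(p)$ onto $H^\alpha$, and the Hilbert norm $\|z\|_\alpha=\min\{\|\omega\|_X:K^*\omega=z\}$ is equivalent to that of $H^\alpha$.

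(K3) $\sup_x\|\kappa_x\|_{\mathcal B^{\alpha-d/2}}\lesssim1$.

On the torus these follow from positivity of $g$ and Parseval's identity. On the cube, $\nabla\log g$ is bounded outside a bounded set, so $g(x-w)\asymp g(x)$ for $w\in\mathcal W$. This gives (K1). For (K3), and for boundedness in (K2), use Parseval's identity when $x$ lies in a large ball, and the bounds on derivatives of $g$ otherwise. For surjectivity, extend $z$ to $H^\alpha(\mathbb R^d)$ and divide its Fourier transform by that of $g(-\cdot)$. The resulting $\omega$ lies in $L^2(\mathbb R^d)\subseteq L^2(p)$.

Now assume (3.1). Let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2(f)$, and define
$$Sv(x)=K(fv)(x)/p(x)=\langle\kappa_x,v\rangle,\qquad A=K^*S.$$
The map $S:L^2(f)\to L^2(p)$ is a conditional expectation, and its adjoint is $K^*$. By (K2), $A$ is a compact, injective, positive contraction. Write its eigenvalues as $\lambda_i^{-2\alpha}$, where $\lambda_i\ge1$, and let $\phi_i$ be orthonormal eigenfunctions. Put
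$$\|v\|_\tau^2=\sum_i\lambda_i^{2\tau}\langle v,\phi_i\rangle^2.$$
Let $v^{<M}$ and $v^{\ge M}$ denote the parts of $v$ with $\lambda_i<M$ and $\lambda_i\ge M$. Since $A^{1/2}$ and $K^*$ have isometric ranges, $\|\cdot\|_\alpha$ is the norm in (K2). Interpolation then gives
$$\|v\|_\tau\asymp\|v\|_{H^\tau}\tag{A.2}$$
for $0\le\tau\le\alpha$. It also gives $\|v^{\ge M}\|_0\lesssim M^{-a}\|v\|_{\mathcal B^a}$ for $0<a<\alpha$.

On the torus, (A.2) holds for $0\le\tau<s+2\alpha$. To see this, note that $p$ and $1/p$ are bounded in $\mathcal B^{s+\alpha}$. Hence $y\mapsto K^*(Ky/p)$ is an isomorphism from $H^\tau$ onto $H^{\tau+2\alpha}$ for $-\alpha\le\tau<s$. Therefore (A.2) holds at $\tau+2\alpha$ whenever $\|v\|_\tau\asymp\|fv\|_{H^\tau}$. The latter relation is true for $-\alpha\le\tau\le0$ by duality, and for $0\le\tau<s$ whenever (A.2) holds at $\tau$. The claim follows by induction.

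Take $\bar s=\alpha$ on the cube and $\bar s=s+\alpha/2$ on the torus. In both cases $\bar s>s$, and (A.2) holds on $[0,\bar s]$. On the torus we have in addition
$$\|Sv\|_\tau\asymp\|Av\|_{H^{\tau+\alpha}}\asymp\|A^{1/2}v\|_\tau\qquad(0\le\tau\le\bar s).\tag{A.3}$$

**A.2. Proof of Theorem 3.1.** Put $p_k=K\bar f_k$, $r_k=p/p_k-1$, $D_k=D(f,\bar f_k)$ and $T_k=\sum_{j<k}D_j$. Jensen's inequality and (K1) give the classical bound
$$D_k-D_{k+1}=\int f\log K^*(p/p_k)\ge D(p,p_k)\gtrsim\|r_k\|_X^2.\tag{A.4}$$
Hence $\sum_j\|r_j\|_X^2\lesssim1$ and, summing by parts, $\sum_{j<k}(j+1)\|r_j\|_X^2\lesssim T_k$.

We have $1-p_k(x)/p(x)=\int\kappa_x(f-\bar f_k)$. Also $|\int z(f-\bar f_k)|\lesssim\|z\|_\alpha\|r_k\|_X$, by (K1) and (K2). Applying (A.1) to $\kappa_x$ gives
$$\|r_k\|_\infty\lesssim M^{d-\alpha}+M^{d/2}\|r_k\|_X$$
for every $M$. Thus $\|r_k\|_\infty\lesssim\|r_k\|_X^c$ for some $c\in(0,1)$. By Hölder's inequality, the tails of $\sum_j\|r_j\|_\infty^2/(j+1)$ tend to zero uniformly in $f$. The Cauchy–Schwarz inequality now shows that, for each $\epsilon>0$,
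$$\sum_{j<k}\|r_j\|_\infty\|r_j\|_X\le C_\epsilon+\epsilon T_k^{1/2}.\tag{A.5}$$

Next consider the logarithms of the iterates. Write
$$\log\bar f_{k+1}-\log\bar f_k=\log(1+K^*r_k)=K^*(1-p_k/p)+e_k.$$
The functions $1+K^*r_k$ are bounded away from zero and bounded in the algebra $H^\alpha$. Therefore $\|\log(1+K^*r_k)-K^*r_k\|_\alpha\lesssim\|r_k\|_X^2$. Since also $r_k-(1-p_k/p)=r_k^2p_k/p$, we obtain
$$\|e_k\|_\alpha\lesssim\|r_k\|_\infty\|r_k\|_X.$$

Fix $z\in H^\alpha$, put $z_k=z-\log\bar f_k$, and let $\omega$ be the solution of $K^*\omega=z_k$ with least norm. The inner product of $z_k$ and $K^*(1-p_k/p)$, for the norm $\|\cdot\|_\alpha$, equals
$$\int\omega(p-p_k)=\int z_k(f-\bar f_k)\ge D_k-D(f,e^z).\tag{A.6}$$
The inequality expresses convexity of $z\mapsto D(f,e^z)$. Consequently,
$$\|z_{k+1}\|_\alpha^2\le\|z_k\|_\alpha^2-2D_k+2D(f,e^z)+C\|r_k\|_\infty\|r_k\|_X\|z_k\|_\alpha+C\|r_k\|_X^2.$$
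Let $Z_k=\max_{j\le k}\|z_j\|_\alpha$. Summing, and using (A.5), we get
$$Z_k^2+T_k\lesssim1+\|z\|_\alpha^2+kD(f,e^z)+Z_k(C_\epsilon+\epsilon T_k^{1/2}).$$
For small $\epsilon$ the last term can be absorbed, and so
$$Z_k^2+T_k\lesssim1+\|z\|_\alpha^2+kD(f,e^z).\tag{A.7}$$
Since $kD_k\le T_k$, this proves (3.2). Truncating and smoothing $\log f$ shows that $\inf_zD(f,e^z)=0$, whence $D_k\to0$. □

The bound on $Z_k$ gives a stronger mode of convergence for smooth targets.

LEMMA A.1. *Assume (3.1), and let $d/2<\sigma'<\min(s,\alpha)$. Then $\|\bar f_k/f-1\|_{\sigma'}\to0$ uniformly over $\mathcal G(s,L)$. For each fixed $k$, $\bar f_k/f$ is bounded in $\mathcal B^s$, uniformly over that class.*

*Proof.* Choose $t\in(\sigma',\min(s,\alpha))$ and put $M=k^{1/(2\alpha)}$. Apply (A.1) to $\log f\in\mathcal B^t$. The resulting $z$ has $D(f,e^z)\lesssim M^{-2t}$, so (A.7) gives $D_k\lesssim M^{-2t}$ and $\|z_k\|_\alpha\lesssim M^{\alpha-t}$.

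Let $u=\log(f/\bar f_k)=(\log f-z)+z_k$. Since $D_k=\int f(u-1+e^{-u})$, we have $\|u\|_0^2\lesssim(1+\|u\|_\infty)D_k$. Now $\|z_k\|_{\sigma'}\le M^{\sigma'}(\|z_k\|_0+M^{-\alpha}\|z_k\|_\alpha)$, and therefore
$$\|u\|_{\sigma'}\lesssim M^{\sigma'-t}(1+\|u\|_{\sigma'})^{1/2}.$$
Thus $\|u\|_{\sigma'}\to0$, which gives the first claim.

Each factor $K^*(p/p_j)$ is bounded in $\mathcal B^s$. This follows from (K2) on the cube, and by induction on $j$ on the torus. The second claim follows. □

**A.3. Sampling errors.** Because $\alpha>d$ and $\gamma<\alpha/(\alpha+d)$, we can fix $\sigma,\sigma'$ such that
$$d/2<\sigma<\sigma'<s,\qquad\sigma+\sigma'\le\alpha,\qquad\gamma(\alpha+d/2+\sigma')<\alpha.$$
If $s>3d/2$ we also require $\sigma+d<s$. For $1\le R\le\log n$, define
$$\rho(M)=RM^{d/2}+M^{d/4}\log n,\qquad N_k=(k+1)^{1/(2\alpha)},\qquad\Delta_k=n^{-1/2}N_k^\alpha\rho(N_k).$$
Then
$$\max_{k\le n^\gamma}N_k^{\sigma'}\Delta_k\to0.\tag{A.8}$$

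Put $\zeta=(P_n-P)\kappa_X$. Given a fixed integer $k_0$, let $\mathcal E$ be the event that the following three bounds hold.

(E1) $\|\zeta^{\ge M}\|_\sigma\le n^{-1/2}M^{\sigma-\alpha}\rho(M)$ for all dyadic $M\in[1,n]$.

(E2) $\|(P_n-P)\kappa_X^{\otimes m}\|\le C_0^mn^{-1/2}\log n$ for all $m\ge2$. The norm is the $m$-fold Hilbert tensor power of $\|\cdot\|_{\alpha-\sigma}$.

(E3) $\|\hat f_j-\bar f_j\|_{\sigma'}\le n^{-1/2}\log n$ for $j\le k_0$.

We show that $\mathcal E$ has high probability if $R$ and $C_0$ are sufficiently large constants.

For (E1), consider $M^{\alpha-\sigma}\kappa_X^{\ge M}$ as a random vector in the norm $\|\cdot\|_\sigma$. By (K3) its squared norm is $O(M^d)$. Since $E\langle\kappa_X,v\rangle^2=\langle Av,v\rangle$, its covariance operator has norm at most 1. Hence $nM^{2\alpha-2\sigma}\|\zeta^{\ge M}\|_\sigma^2$ has mean $O(M^d)$ and variance $O(M^d+M^{2d}/n)$. By Chebyshev's inequality, (E1) fails with probability at most a constant multiple of
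$$\sum_{\text{dyadic }M\le n}\frac{M^d+M^{2d}/n}{(M^d+\log^2n)^2}\to0.$$

For (E2), (K3) bounds the second moment of the norm by $C^{2m}/n$. Apply Markov's inequality and sum over $m$.

For (E3), (K1) and (K3) show that the update (2.1) is Lipschitz on $H^{\sigma'}$-bounded sets of densities, whatever the data. At the nonrandom density $\bar f_j$ it differs from the exact update by an average of $n$ independent, bounded, centered elements of $H^{\sigma'}$. Induction gives $\|\hat f_j-\bar f_j\|_{\sigma'}=O_p(n^{-1/2})$.

If $R=\log n$, Markov's inequality suffices for (E1) too. Only second moments are then used, so $\mathcal E$ also has high probability when $P_n$ is replaced by the bootstrap distribution $P_n^*$.

**A.4. Proofs of Theorem 3.2 and Corollary 3.3.** Define
$$v_k=\hat f_{k_0+k}/f-1,\qquad\zeta_k=\sum_{j<k}(I-A)^j\zeta.$$
For any norm $\|\cdot\|_*$, put
$$Q_k^*=\|v_k\|_*+(k+1)^{1/2}\|A^{1/2}v_k\|_*+(k+1)\|\zeta-Av_k\|_*.$$
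Write $\theta_k$ for this quantity when the norm is $\|\cdot\|_\sigma$. The next result is deterministic.

PROPOSITION A.2. *Assume (3.1). There is a $k_0$ such that, on $\mathcal E$, for large $n$ and all $0\le k\le n^\gamma$,*
$$\|v_k\|_0\lesssim N_k^{-s}+\Delta_k,\qquad\theta_k\lesssim N_k^\sigma(N_k^{-s}+\Delta_k),\tag{A.9}$$
*and, for $l\in\{0,\frac12,1\}$,*
$$(k+1)^l\|A^l(v_k-\zeta_k)\|_0\lesssim N_k^{-s}+\Delta_0+(\log n)\max_{j\le k}\theta_j\Delta_j.\tag{A.10}$$

*Proof. Step 1: the recursion.* Let $\eta_k=Sv_k$. The multiplier in (2.1) is $P_n\{\kappa_X/(1+\eta_k(X))\}$. It equals $1+\zeta-Av_k+E_k-H_k$, where
$$E_k=K^*\Bigl(\frac{\eta_k^2}{1+\eta_k}\Bigr),\qquad H_k=(P_n-P)\Bigl\{\kappa_X\frac{\eta_k(X)}{1+\eta_k(X)}\Bigr\}.$$
Thus $v_{k+1}=(I-A)v_k+\zeta+G_k$, with
$$G_k=v_k(\zeta-Av_k)+(1+v_k)(E_k-H_k).$$
Solving this recursion gives
$$v_k=(I-A)^kv_0+\zeta_k+\sum_{j<k}(I-A)^{k-1-j}G_j.\tag{A.11}$$

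*Step 2: the nonlinear term.* For $\tau\in\{0,\sigma\}$, introduce a norm which discounts frequencies below $M$:
$$\|v\|_{\tau,M}^2=\sum_i\lambda_i^{2\tau}\min(1,\lambda_i/M)^{2(\bar s-\tau)}\langle v,\phi_i\rangle^2.$$
It is equivalent to $\inf_z(\|v-z\|_\tau+M^{\tau-\bar s}\|z\|_{\bar s})$. In this step and the next, $\|\cdot\|_*$ denotes either $\|\cdot\|_\tau$ or $\|\cdot\|_{\tau,M}$. Each of these is at most $\|\cdot\|_\sigma$, and
$$\|uv\|_*\lesssim\|u\|_\sigma\|v\|_*+\|v\|_\sigma\|u\|_*.\tag{A.12}$$
This is clear for $\|\cdot\|_\tau$. For $\|\cdot\|_{\tau,M}$, write
$$uv=u^{<M}v^{<M}+(u^{\ge M}v+u^{<M}v^{\ge M}).$$
Bound the first term in $H^{\bar s}$ by Moser's inequality, and the second in $H^\tau$. In both cases use the fact that spectral projections do not increase $\|\cdot\|_\sigma$, which dominates the supremum norm.

We claim that, if $\theta_k$ is below a fixed small constant, then
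$$(k+1)\|G_k\|_*\lesssim\theta_k(Q_k^*+\Delta_k).\tag{A.13}$$
By (K3), $\|\eta_k\|_\infty\lesssim\|v_k\|_{\sigma-\alpha}=\|A^{1/2}v_k\|_\sigma$, which is small. We first show that
$$\|E_k\|_*\lesssim\|A^{1/2}v_k\|_\sigma\|A^{1/2}v_k\|_*.\tag{A.14}$$

On the torus, (A.3) and interpolation give $\|\eta_k\|_*\lesssim\|A^{1/2}v_k\|_*$, and $K^*$ is bounded for $\|\cdot\|_*$. Expanding $\eta_k^2/(1+\eta_k)$ in powers of $\eta_k$ and using (A.12) proves (A.14).

On the cube, (K2) gives
$$\|E_k\|_\alpha\lesssim\|\eta_k\|_\infty\|\eta_k\|_X\lesssim\|A^{1/2}v_k\|_\sigma\|A^{1/2}v_k\|_0.$$
This implies (A.14), because $\bar s=\alpha$ and so $M^{\tau-\alpha}\|v\|_0\le\|v\|_{\tau,M}\le M^{\tau-\alpha}\|v\|_\alpha$.

For $H_k$, expand in powers of $\eta_k(X)=\langle\kappa_X,v_k\rangle$. The $m$th term is a contraction of $(P_n-P)\kappa_X^{\otimes(m+1)}$ with $v_k^{\otimes m}$. By (E2),
$$\|H_k\|_\sigma\le\|H_k\|_{\alpha-\sigma}\le\frac{\log n}{n^{1/2}}\sum_{m\ge1}C_0^{m+1}\|v_k\|_{\sigma-\alpha}^m\lesssim\frac{\theta_k\Delta_k}{k+1}.$$
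Together with (A.12) and (A.14), this proves (A.13).

*Step 3: the linear terms.* For $\lambda\ge1$ and $l\in\{0,\frac12,1\}$,
$$\lambda^{-2\alpha l}(1-\lambda^{-2\alpha})^m\lesssim(m+1)^{-l}\min(1,\lambda/N_m)^{\bar s}.$$
Therefore
$$\begin{aligned}\|A^l(I-A)^mv\|_*&\lesssim(m+1)^{-l}\|v\|_*,\\ \|A^l(I-A)^mv\|_\tau&\lesssim(m+1)^{-l}\|v\|_{\tau,N_m}.\end{aligned}\tag{A.15}$$

Note that $\zeta-A\zeta_k=(I-A)^k\zeta$. Each of $\zeta_k$, $(k+1)^{1/2}A^{1/2}\zeta_k$ and $(k+1)(\zeta-A\zeta_k)$ is thus obtained from $\zeta$ by a spectral multiplier of size $O\{N_k^\alpha\min(\lambda,N_k)^\alpha\}$. Apply (E1) to each dyadic band below $N_k$, and once to the remaining frequencies. This gives
$$\|\zeta_k\|_\tau+(k+1)^{1/2}\|A^{1/2}\zeta_k\|_\tau+(k+1)\|\zeta-A\zeta_k\|_\tau\lesssim N_k^\tau\Delta_k.\tag{A.16}$$

*Step 4: propagation of bounds.* Put $\bar v=\bar f_{k_0}/f-1$. By (E3), $\|v_0-\bar v\|_\sigma\lesssim\Delta_0$. Suppose that, for some $\Lambda>0$ and $t\in\{\sigma',s\}$,
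$$\|\bar v\|_{\tau,M}\le\Lambda M^{\tau-t}\qquad\text{for all }M.\tag{A.17}$$
Define $b_k(M)=\Lambda M^{\tau-t}+N_k^\tau\Delta_k$, which increases with $k$, and the norm
$$[v]_k=\max\Bigl\{\frac{\|v\|_\tau}{b_k(N_k)},\ \sup_{M\ge N_k}\frac{\|v\|_{\tau,M}}{b_k(M)}\Bigr\}.$$
For $j<k$ we have
$$[A^l(I-A)^{k-1-j}v]_k\lesssim(k-j)^{-l}[v]_j.$$
Indeed, the first bound in (A.15) handles the supremum over $M$. It also handles $\|\cdot\|_\tau$ when $j\ge k/2$, since then $N_j\asymp N_k$. When $j<k/2$ we use the second bound, since then $N_{k-1-j}\asymp N_k$.

Let $U_k$ denote $Q_k^*$ for the norm $[\cdot]_k$. By (A.15)–(A.17), the first two terms of (A.11) contribute $O(1)$ to $U_k$. As long as $\theta_j$ is small for $j<k$, (A.13) gives $(j+1)[G_j]_j\lesssim\theta_j(U_j+1)$. Since $(k+1)/\{(j+1)(k-j)\}=(j+1)^{-1}+(k-j)^{-1}$, we conclude that
$$U_k\le C+C\sum_{j<k}\Bigl(\frac1{j+1}+\frac1{k-j}\Bigr)\theta_j(U_j+1).\tag{A.18}$$
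Here $C$ does not depend on $\Lambda$ or $k_0$. We also note that
$$\sup_k\sum_{j<k}\Bigl(\frac1{j+1}+\frac1{k-j}\Bigr)N_j^{\sigma-\sigma'}<\infty.\tag{A.19}$$

*Step 5: closing the induction.* Let $\epsilon>0$ be small. By Lemma A.1 we may fix $k_0$ so that $\|\bar v\|_{\sigma'}\le\epsilon$ throughout $\mathcal G(s,L)$. Then (A.17) holds with $(\tau,t,\Lambda)=(\sigma,\sigma',\epsilon)$. For this choice and large $n$, (A.8) gives
$$\theta_j\le U_jb_j(N_j)\le2\epsilon U_jN_j^{\sigma-\sigma'}.$$
If $U_j\le2C$ for all $j<k$, and $\epsilon$ is small enough, then (A.18) applies, and with (A.19) it gives $U_k\le2C$. By induction,
$$\theta_k\le4C\epsilon N_k^{\sigma-\sigma'}\qquad(k\le n^\gamma).\tag{A.20}$$

By the second part of Lemma A.1, (A.17) also holds with $t=s$, either value of $\tau$, and some fixed $\Lambda$. In view of (A.19) and (A.20), the coefficients of $U_j+1$ in (A.18) sum to at most $\frac12$ if $\epsilon$ was chosen small enough. So $U_k\lesssim1$ for these choices too, which proves (A.9).

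Taking $\tau=0$, we have also shown that, for $j<k$,
$$(j+1)\|G_j\|_0\lesssim\theta_j(N_j^{-s}+\Delta_j),\qquad(j+1)\|G_j\|_{0,N_k}\lesssim\theta_j(N_k^{-s}+\Delta_j).$$
Insert these in (A.11), using the first for $j\ge k/2$ and the second for $j<k/2$. By (A.15), the left side of (A.10) is at most a constant multiple of
$$N_k^{-s}+\Delta_0+\sum_{j<k}\Bigl(\frac1{j+1}+\frac1{k-j}\Bigr)\theta_j(N_k^{-s}+\Delta_j).$$
Now (A.19) and (A.20) give (A.10). □

To prove Theorem 3.2, take $R$ constant in (A.9). The term of $\Delta_k$ containing $\log n$ is dominated by the other term unless $N_k^{d/4}\le\log n$, and in that case it is $o(N_k^{-s})$. The first $k_0$ iterates are covered by (E3), and the shift of index by $k_0$ affects only the constant. This proves (3.3).

Since $s>d/2$, we may choose $\gamma>2\alpha/(2s+2\alpha+d)$, and then (3.4) follows. For $k\ge k_*=\lceil n^{2\alpha/(2s+2\alpha+d)}\rceil$ the second term in (3.3) dominates the first. Hence $k_*$ satisfies (2.2), so $\hat k\le k_*$, and
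$$\|\hat f_{\hat k}-f\|_{L^2}\le(4C_*+2C)n^{-1/2}k_*^{(2\alpha+d)/(4\alpha)}.$$
This proves Corollary 3.3. □

**A.5. Proofs of Theorems 3.5 and 3.7.** We again ignore the fixed shift $k_0$. Put $N=N_k$, $\Delta=n^{-1/2}N^\alpha$ and $y=v_k-\zeta_k$. For the values of $k$ in either theorem, $N^{-s}\lesssim\Delta\lesssim N^{-s}(\log n)^C$. By (A.9) and the condition $\sigma+d<s$, we have for $j\le k$ and some $c>0$,
$$(\log n)\theta_j\Delta_j\lesssim(\log n)^C\Delta\bigl\{(N_j/N)^\alpha N_j^{\sigma+d/2-s}+N^{\sigma+d-s}\bigr\}\lesssim n^{-c}\Delta.$$
Therefore, on $\mathcal E$,
$$(k+1)^l\|A^ly\|_0\lesssim N^{-s}+n^{-c}\Delta\qquad(l=0,\tfrac12,1).\tag{A.21}$$
Moreover,
$$\int\varphi(\hat f_k-f)=(P_n-P)\omega_k+\langle\varphi,y\rangle,\qquad\omega_k=S\sum_{j<k}(I-A)^j\varphi,\tag{A.22}$$
where
$$\|\omega_k\|_X^2\asymp\sum_i\lambda_i^{-2\alpha}\min(\lambda_i,N)^{4\alpha}\langle\varphi,\phi_i\rangle^2.\tag{A.23}$$

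If $\varphi\in\mathcal B^a$ with $a<\alpha$, then $\|\omega_k\|_X\lesssim N^{\alpha-a}$ and
$$|\langle\varphi,y\rangle|\le\|\varphi^{\ge N}\|_0\|y\|_0+\|\varphi^{<N}\|_\alpha\|A^{1/2}y\|_0\lesssim N^{-a}(N^{-s}+n^{-c}\Delta).\tag{A.24}$$
In Theorem 3.5 we have $\Delta\asymp N^{-s}$, so both terms in (A.22) are $O_p(N^{-s-a})$.

When $d=1$, indicators of intervals lie in $\mathcal B^{1/2}$, and $|w-x|^q$ lies in $\mathcal B^{q+1/2}$ on $[0,1]$. Also $\|\hat f_k/f-1\|_\infty\to0$ on $\mathcal E$, by (A.20). The mean value theorem then gives
$$\hat\xi_u-\xi_u=-\{1+o_p(1)\}\{\widehat F_k(\xi_u)-u\}/f(\xi_u).\tag{A.25}$$
This proves Theorem 3.5(a).

If $\varphi\in H^\alpha$, then $\|\omega_k-\omega\|_X=\|(I-A)^k\varphi\|_\alpha\to0$. By (A.21),
$$|\langle\varphi,y\rangle|\le\|\varphi^{\ge M}\|_\alpha\|A^{1/2}y\|_0+\|\varphi^{<M}\|_{2\alpha}\|Ay\|_0\lesssim n^{-1/2}\bigl\{\|\varphi^{\ge M}\|_\alpha+(M/N)^\alpha\bigr\}.$$
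Taking $M=N^{1/2}$ proves Theorem 3.5(b).

For Theorem 3.7 let $\varphi=1_{[0,x]}$. Its $L^2$ moduli of smoothness of every order, at scale $1/M$, are of exact order $M^{-1/2}$. Hence $\|\varphi\|_{0,N}^2\asymp N^{-1}$. Since $\|\varphi^{\ge M}\|_0^2\lesssim M^{-1}$ for every $M$, frequencies outside $[N/C,CN]$ account for at most half of this quantity when $C$ is large. So (A.23) gives $\|\omega_k\|_X^2\asymp N^{2\alpha-1}$. As $A1=1$, we have $P\omega_k=F_W(x)$, and therefore
$$V_n:=n^{-1}\operatorname{var}\omega_k(X)\asymp\Delta^2/N.$$
By (K3),
$$\|\omega_k\|_\infty\lesssim\sum_{\text{dyadic }M}M^{1/2-\alpha}\min(M,N)^{2\alpha}M^{-1/2}\lesssim N^\alpha.$$
Thus $\|\omega_k\|_\infty^2/\operatorname{var}\omega_k(X)\lesssim N=o(n)$, and Lindeberg's condition holds. Here $N^{-s}=o(\Delta)$, so the remainder in (A.24) is $o(V_n^{1/2})$. With (A.25), this proves asymptotic normality.

The same argument applies to $P_n^*$, with $R=\log n$ and the same function $\omega_k$. Subtracting the two expansions gives
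$$\widehat F_k^*(x)-\widehat F_k(x)=(P_n^*-P_n)\omega_k+o_p(V_n^{1/2}).$$
The bound on $\|\omega_k\|_\infty$ shows that the ratio of the sample variance of $\omega_k$ to its true variance tends to 1 in probability. It also gives Lindeberg's condition conditionally on the data. The bootstrap version of (A.25) completes the proof. □

**A.6. Proof of Theorem 3.4.** Rescale so that $g$ is standard normal. For any density $f'$ on the cube, put $p'=Kf'$ and $h^2=D(p,p')$. The ratios $p'/g$ and $g/p'$ are at most $Ce^{C|x|}$.

Let $\mathrm{He}_\iota$ be the Hermite polynomial with multi-index $\iota$, and put $\mu_\iota=\int w^\iota(f'-f)=\int\mathrm{He}_\iota(p'-p)$. Cauchy's estimate for the generating function gives
$$|\mathrm{He}_\iota(x)|\le C^{|\iota|+1}(\iota!)^{1/2}e^{|x|^2/10}.$$
Since $h$ dominates the Hellinger distance, it follows that
$$|\mu_\iota|\le C^{|\iota|+1}\min\{1,(\iota!)^{1/2}h\}\le C^{|\iota|+1}(\iota!)^{5/12}h^{5/6}.\tag{A.26}$$
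The expansion $(p'-p)/g=\sum_\iota\mu_\iota\mathrm{He}_\iota/\iota!$ now shows that
$$\|p'/p-1\|_{L^4(p)}+\|p/p'-1\|_{L^4(p)}\lesssim h^{5/6}.\tag{A.27}$$
Also, $K^*(p/p')$ is bounded away from zero. The function $K^*(p/p'-1)$ and each of its derivatives are bounded on the cube by a multiple of $\int|p-p'|e^{C|x|}dx\lesssim h$.

The functions $g(x-w)/p'(x)$ and $\log\{p'(x)/g(x)\}$, and their $x$-derivatives up to order $d$, are bounded by $Ce^{C|x|}$. They therefore lie in a fixed ball of an exponentially weighted space $H^d(\mathbb R^d)$, in which evaluation at $x$ has norm $O(e^{C'|x|})$. The norm of $P_n-P$ in the dual Hilbert space has second moment $O(n^{-1})$. With high probability, then, $|P_n-P|$ is at most $\epsilon_n=n^{-1/2}\log n$ on all these functions. We work on that event.

Define $p_j$, $r_j$ and $D_j$ as in Appendix A.2, but with $\hat f_j$ in place of $\bar f_j$, and put $h_j^2=D(p,p_j)$. Uniformly on the cube,
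$$\log\hat f_{j+1}-\log\hat f_j=\log(1+K^*r_j)+O(\epsilon_n).$$
As in (A.4), $D_{j+1}\le D_j-h_j^2+O(\epsilon_n)$, and so $\sum_{j<k}h_j^2\lesssim1$. The EM algorithm does not decrease the likelihood, so $h_k^2\le\min_{j<k}h_j^2+2\epsilon_n\lesssim k^{-1}$. Furthermore, for $j\le k$,
$$\log\hat f_j=K^*\Omega_j-q_j+O(k\epsilon_n),\qquad\Omega_j=\sum_{i<j}r_i,$$
where
$$q_j=-\log\hat f_0+\sum_{i<j}\{K^*r_i-\log(1+K^*r_i)\}.$$
Because $\sum_{i<k}h_i^2\lesssim1$, the functions $q_j$ have uniformly bounded derivatives of each order.

Expand the nonnegative quantity $\|\Omega_k\|_X^2$ as a telescoping sum, and use $r_j=(1-p_j/p)+r_j(1-p_j/p)$. With (A.27) and Hölder's inequality, this gives
$$-\sum_{j<k}\int(K^*\Omega_j)(f-\hat f_j)\lesssim\Bigl(1+\sum_{j<k}h_j^{5/6}\Bigr)\sum_{j<k}h_j^{5/3}\lesssim k^{3/4}.\tag{A.28}$$

Let $m=\lfloor\log k/(2\log\log k)\rfloor$, so that $m\asymp m_n$. The functions $\log f+q_j$ are bounded in $\mathcal B^s$. There are therefore uniformly bounded polynomials $\pi_j$, of degree at most $m$, with $\|\log f+q_j-\pi_j\|_{L^2}\lesssim m^{-s}$. To construct them, extend to the interior of a larger cube, make a cosine substitution and take de la Vallée Poussin means. Then $D(f,e^{\pi_j-q_j})\lesssim m^{-2s}$.

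The coefficients of $\pi_j$ have absolute sum at most $C^m$, so (A.26) gives
$$\Bigl|\int\pi_j(f-\hat f_j)\Bigr|\le C^m(m!)^{1/2}h_j\lesssim k^{1/3}h_j.$$
Apply the convexity inequality in (A.6) with $z=\pi_j-q_j$, average over $j<k$, and use (A.28). The result is
$$D_k\le\frac1k\sum_{j<k}D_j+O(k\epsilon_n)\lesssim m^{-2s}+k^{-1/6}+k^{-1/4}+k\epsilon_n\lesssim m^{-2s}.$$

When $d=1$, the same construction gives $1_{[0,x]}=\pi+e$, where $\pi$ has degree at most $m$, $\|e\|_\infty\lesssim1$ and $\|e\|_{L^2}\lesssim m^{-1/2}$, uniformly in $x$. The polynomial contributes $O(k^{1/3}h_k)=O(k^{-1/6})$ to $\widehat F_k(x)-F_W(x)$. For the remaining term, write
$$\hat f_k-f=2f^{1/2}(\hat f_k^{1/2}-f^{1/2})+(\hat f_k^{1/2}-f^{1/2})^2.$$
This gives $|\int e(\hat f_k-f)|\lesssim m^{-1/2}D_k^{1/2}+D_k\lesssim m^{-s-1/2}$. □

**A.7. Proof of Theorem 3.6.** We perturb the uniform density, and use the reductions to testing in Tsybakov (2009, Theorems 2.2 and 2.5).

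Suppose first that $g\in\mathcal F(\alpha)$, and define the norms of Appendix A.1 with $f=1$. The $\chi^2$ divergence of $K(1+v)$ from $K1$ is $\|v\|_{-\alpha}^2$. Let $\psi\ne0$ be a partial derivative, of order greater than $\alpha$, of a smooth function with compact support.

For (3.4), take $\psi$ supported in $(0,1)^d$, an integer $N\asymp n^{1/(2s+2\alpha+d)}$, and
$$v(w)=cN^{-s}\sum_{m\in\{0,\dots,N-1\}^d}\pm\psi(Nw-m).$$
For small $c$ we have $1+v\in\mathcal G(s,L)$ and $n\|v\|_{-\alpha}^2\lesssim c^2N^d$. The Varshamov–Gilbert lemma supplies $\exp(c'N^d)$ choices of signs whose mutual $L^2$ distances are of order $N^{-s}$. Fano's inequality gives the bound.

For (3.6) and (3.7), take $N\asymp n^{1/(2s+2\alpha)}$ and $v(w)=cN^{1/2-s}\psi\{N(w-x)\}$. Then $1+v\in\mathcal G(s,L)$ and $n\|v\|_{-\alpha}^2\lesssim c^2$. Neither $1_{\{w\le0\}}$ nor $|w|^q$ is a polynomial, so $\psi$ can be chosen to have nonzero integral against both. The perturbation then changes $F_W(x)$, and the quantile of level $x$, by amounts of order $N^{-s-1/2}$. It changes $\nu_q$ by an amount of order $N^{-s-q-1/2}$.

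For normal errors let $m=\lceil2m_n\rceil$. Consider real trigonometric polynomials in $w_1$ with frequencies $2\pi l$, where $m<l\le2m+1$. Those orthogonal to $1,w_1,\dots,w_1^m$ form a space of dimension greater than $m$. Take $v$ in this space with $\|v\|_{L^2}=cm^{-s}$. Then $1+v\in\mathcal G(s,L)$, and its Hellinger distance from 1 is of order $m^{-s}$. The Hermite expansion in Appendix A.6 bounds the $\chi^2$ divergence of $K(1+v)$ from $K1$ by $C^m/m!=o(n^{-1})$. This gives the lower bound for the first rate in (3.5).

Finally, every $m$-dimensional space of continuous functions on $[0,1]$ contains a function $V\ne0$ with $\|V\|_\infty\ge m^{1/2}\|V\|_{L^2}$, as one sees from its reproducing kernel. Apply this to the mean-zero primitives of our trigonometric polynomials. It allows $v$ to be chosen so that $\sup_x|\int_0^xv|\gtrsim m^{-s-1/2}$, which gives the lower bound for the second rate. □

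## REFERENCES

AUBIN-FRANKOWSKI, P.-C., KORBA, A. and LÉGER, F. (2022). Mirror descent with relative smoothness in measure spaces, with application to Sinkhorn and EM. *Adv. Neural Inf. Process. Syst.* **35**.

BISSANTZ, N., HOHAGE, T., MUNK, A. and RUYMGAART, F. (2007). Convergence rates of general regularization methods for statistical inverse problems and applications. *SIAM J. Numer. Anal.* **45** 2610–2636.

BURGER, M., RESMERITA, E. and BENNING, M. (2020). An entropic Landweber method for linear ill-posed problems. *Inverse Problems* **36** 015009.

CARROLL, R. J. and HALL, P. (1988). Optimal rates of convergence for deconvolving a density. *J. Amer. Statist. Assoc.* **83** 1184–1186.

CSISZÁR, I. and TUSNÁDY, G. (1984). Information geometry and alternating minimization procedures. *Statist. Decisions* Suppl. **1** 205–237.

D'AGOSTINI, G. (1995). A multidimensional unfolding method based on Bayes' theorem. *Nucl. Instrum. Methods Phys. Res. A* **362** 487–498.

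DATTNER, I., GOLDENSHLUGER, A. and JUDITSKY, A. (2011). On deconvolution of distribution functions. *Ann. Statist.* **39** 2477–2501.

DATTNER, I., REISS, M. and TRABS, M. (2016). Adaptive quantile estimation in deconvolution with unknown error distribution. *Bernoulli* **22** 143–192.

EGGERMONT, P. P. B. and LARICCIA, V. N. (1997). Nonlinearly smoothed EM density estimation with automated smoothing parameter selection for nonparametric deconvolution problems. *J. Amer. Statist. Assoc.* **92** 1451–1458.

FAN, J. (1991). On the optimal rates of convergence for nonparametric deconvolution problems. *Ann. Statist.* **19** 1257–1272.

HALL, P. and LAHIRI, S. N. (2008). Estimation of distributions, moments and quantiles in deconvolution problems. *Ann. Statist.* **36** 2110–2134.

HUNDRIESER, S. and MANOLE, T. (2026). Minimax optimality of the NPMLE for Gaussian mixtures in Hellinger distance. arXiv:2610.30109.

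JIN, Q. (2022). Convergence rates of a dual gradient method for constrained linear ill-posed problems. *Numer. Math.* **151** 841–871.

LAIRD, N. M. and LOUIS, T. A. (1991). Smoothing the non-parametric estimate of a prior distribution by roughening: A computational study. *Comput. Statist. Data Anal.* **12** 27–37.

LEPSKII, O. V. (1990). On a problem of adaptive estimation in Gaussian white noise. *Theory Probab. Appl.* **35** 454–466.

LUCY, L. B. (1974). An iterative technique for the rectification of observed distributions. *Astron. J.* **79** 745–754.

MÜLTHEI, H. N. and SCHORR, B. (1989). On properties of the iterative maximum likelihood reconstruction method. *Math. Methods Appl. Sci.* **11** 331–342.

NEUBAUER, A. (2000). On Landweber iteration for nonlinear ill-posed problems in Hilbert scales. *Numer. Math.* **85** 309–328.

RESMERITA, E., ENGL, H. W. and IUSEM, A. N. (2007). The expectation-maximization algorithm for ill-posed integral equations: A convergence analysis. *Inverse Problems* **23** 2575–2588.

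RICHARDSON, W. H. (1972). Bayesian-based iterative method of image restoration. *J. Opt. Soc. Amer.* **62** 55–59.

RUNST, T. and SICKEL, W. (1996). *Sobolev Spaces of Fractional Order, Nemytskij Operators, and Nonlinear Partial Differential Equations*. de Gruyter, Berlin.

SCRICCIOLO, C. (2026). Adaptive minimax multivariate $L^1$-deconvolution: Harmonic-mean rates under noise filtering, and a 1-Wasserstein equivalence. arXiv:2610.11760.

SHEPP, L. A. and VARDI, Y. (1982). Maximum likelihood reconstruction for emission tomography. *IEEE Trans. Med. Imaging* **1** 113–122.

SILVERMAN, B. W., JONES, M. C., WILSON, J. D. and NYCHKA, D. W. (1990). A smoothed EM approach to indirect estimation problems, with particular reference to stereology and emission tomography. *J. Roy. Statist. Soc. Ser. B* **52** 271–324.

TSYBAKOV, A. B. (2009). *Introduction to Nonparametric Estimation*. Springer, New York.

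VAN DER VAART, A. W. (1998). *Asymptotic Statistics*. Cambridge Univ. Press.

XIONG, Y., JU, N. P. and RAO, V. (2026). Statistical properties of nonparametric MLE under Laplace noise. arXiv:2608.25997.
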